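\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[BO breathers on bounded backgrounds]{\bf Construction and classification of breathers of the Benjamin--Ono equation on bounded backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Pelinovsky found bright and dark breathers of the Benjamin--Ono (BO) equation on a traveling periodic wave. We show that breathers can be placed on every smooth bounded solution, one for each of finitely many points chosen in the gaps of its Lax spectrum, and that the determinant defining them never vanishes. We then classify the smooth bounded solutions that are periodic in time in a moving frame, with no condition at spatial infinity. Each is a multi-phase wave, almost periodic in space, or such a wave carrying exactly one breather. In particular, the known bright and dark breathers are the only traveling breathers on the periodic wave.
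\end{abstract}

\maketitle

\section{Introduction}

The Benjamin--Ono (BO) equation is an integrable model of internal waves in deep water. With $D=-i\partial_x$, it reads
\begin{equation}\label{BO}
u_t+2uu_x-|D|u_x=0 .
\end{equation}
It has the traveling periodic wave
\begin{equation}\label{per}
u_{\rm per}(x,t)=\frac{k\sinh\phi}{\cos k(x-c_0t-\xi_0)+\cosh\phi},\qquad c_0=k\coth\phi,\quad k,\phi>0 .
\end{equation}
Chen and Pelinovsky \cite{CP} gave a determinant formula for $N$ solitary waves on this background, with any distinct speeds $c_j>0$ such that $|c_j-c_0|>k$. A single such wave is periodic in time in its own frame. It is called a bright breather if $c_1>c_0+k$ and a dark breather if $c_1<c_0-k$. Their formula comes from degenerating multi-periodic solutions, and they left open whether its determinants can vanish on the real line.

The aim of this paper is to remove the restriction on the background and to find all breathers. A \emph{bounded solution} is a real solution of \eqref{BO} in $C^\infty(\R;C_b^\infty(\R))$. For such functions, $|D|u=\frac1{2\pi}\int_\R s^{-2}\,(2u(x)-u(x+s)-u(x-s))\,ds$. Let $\Pi$ be the projection onto the Hardy space $L^2_+(\R)$ and put $\T_uf=\Pi(uf)$. The Lax operator $L_u=D-\T_u$ is self-adjoint on $L^2_+$, and its spectrum $\sigma(L_u)$ does not depend on $t$. For the wave \eqref{per}, the spectrum is $[-\frac12(c_0+k),-\frac12(c_0-k)]\cup[0,\infty)$.

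\begin{theorem}\label{th1}
Let $u$ be a bounded solution, and let $c_1,\dots,c_N$ be distinct real numbers with $\nu_j=-c_j/2\notin\sigma(L_u)$. Let $\tau(z,t)$ be the $N\times N$ matrix defined in Section \ref{sec3}, which contains $N$ arbitrary real phases. Then $\det\tau$ has no zeros in ${\rm Im}\,z\ge0$, and
\begin{equation}\label{hat}
\hat u=u-2\partial_x\arg\det\tau
\end{equation}
is a bounded solution. At each time $\hat u-u=O(1/|x|)$, and every $\nu_j$ is an eigenvalue of $L_{\hat u}$. If $u=u_{\rm per}$, then $\hat u$ is the solution of \cite[Theorem 1]{CP}, and the two determinants there do not vanish for any $(x,t)\in\R^2$.
\end{theorem}

For $N=1$ we call $\hat u$ a \emph{breather of speed $c_1$ on $u$}. Our main result concerns all solutions that satisfy, for some $c\in\R$ and $T>0$,
\begin{equation}\label{rel}
u(x+cT,t+T)=u(x,t).
\end{equation}
To state it, we describe the backgrounds that occur. Let $\Sigma$ be a union of bands $[\lambda_j,\mu_j]$ with $\lambda_0<\mu_0<\lambda_1<\cdots$. Either $\lambda_j\to\infty$, or there are finitely many bands and the last one is a half-line. Put $k_j=\mu_j-\lambda_j$ and
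\begin{equation}\label{h}
h(\zeta)=\frac1{\lambda_0-\zeta}\prod_{j\ge1}\frac{\mu_{j-1}-\zeta}{\lambda_j-\zeta}=\sum_j\frac{r_j^2}{\lambda_j-\zeta},\qquad r_j>0,
\end{equation}
and assume that $\sum r_j^2=1$ and $\sum\lambda_j^2r_j^2<\infty$. For ${\rm Im}\,z>0$, consider the linear system
\begin{equation}\label{sys}
\sum_mr_mp_m=1,\qquad \sum_m\frac{r_mp_m}{\lambda_m-\mu_j}=\sqrt{h'(\mu_j)}\,e^{i(k_jz+\theta_j)}p_j ,
\end{equation}
with one real phase $\theta_j$ and one equation of the second kind for each bounded band. We will see that it has at most one solution $p\in\ell^2$. A bounded solution $v$ is a \emph{multi-phase wave with spectrum $\Sigma$} if $\sigma(L_v)=\Sigma$ and its Poisson extension to ${\rm Im}\,z>0$ is
\begin{equation}\label{wave}
v(z,t)=\sum_j\lambda_jr_j^2-2\,{\rm Re}\sum_j\lambda_jr_jp_j(z,t),
\end{equation}
where $p\in\ell^2$ solves \eqref{sys} with $\theta_j=\theta_j(0)+(\mu_j^2-\lambda_j^2)t$.

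\begin{theorem}\label{th2}
A bounded solution $u$ satisfies \eqref{rel} if and only if there is a multi-phase wave $v$ whose bounded bands obey
\begin{equation}\label{res}
k_j(c+\lambda_j+\mu_j)T\in2\pi\Z ,
\end{equation}
and one of the following holds:
\begin{enumerate}
\item[(i)] $u=v$;
\item[(ii)] $-c/2\notin\sigma(L_v)$, and $u$ is a breather of speed $c$ on $v$.
\end{enumerate}
In both cases $v$ is Bohr almost periodic in $x$.
\end{theorem}

\begin{corollary}\label{cor}
Let $u$ be a bounded solution satisfying \eqref{rel}. Suppose that $u(x,0)-u_{\rm per}(x,0)\to0$ as $x\to+\infty$, or as $x\to-\infty$. Then either $u=u_{\rm per}$, or $c>0$, $|c-c_0|>k$, and $u$ is a bright or dark breather of \cite{CP}.
\end{corollary}

No rate of convergence is assumed in the corollary. The theorem excludes breathers with $-c/2$ inside a band or at its edge, and fronts joining two different almost periodic waves. We do not determine which infinite sequences of bands are realized by smooth solutions.

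These results are related to earlier work as follows.

\begin{enumerate}
\item {\bf Explicit solutions.} With finitely many bands, \eqref{sys} is the Baker--Akhiezer system of Dobrokhotov and Krichever \cite{DK}, which gives the multi-periodic waves of \cite{SI}. Nakamura \cite{Na} found a B\"acklund transformation for \eqref{BO}. The algebra behind \eqref{hat} is that of the binary Darboux transformation \cite{MS}. What Theorem \ref{th1} adds is the construction of Jost functions, and the proof of regularity, for an arbitrary bounded background.

\item {\bf Rigidity.} Amick and Toland \cite{AT} classified the bounded traveling waves, for which \eqref{rel} holds with every $T$. Solutions periodic in both variables were studied in \cite{AW}, and they are described by the Birkhoff coordinates of \cite{GK,GKT}. For decaying solutions, breathers are excluded by the results of \cite{MP} and by the long-time asymptotics of \cite{GGM,BKV}. These works assume a stationary profile, spatial periodicity, or decay. Theorem \ref{th2} assumes none of the three.

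\item {\bf The Lax operator.} We use the commutation between the Lax flow and frequency shifts that underlies G\'erard's explicit formula \cite{Ge}; see also \cite{KLV}. For periodic potentials, $h$ is the generating function of \cite{GK}, and its link with spectral shift functions appears in \cite{Mo}. Wang \cite{Wa} recently proved that every real datum in $C_b^\infty(\R)$ gives a unique bounded solution, by testing the Lax pair on Hardy kernels. Hence Theorem \ref{th1} applies to all such data.
\end{enumerate}

Section \ref{sec2} constructs the Jost functions, and Section \ref{sec3} proves Theorem \ref{th1}. Section \ref{sec4} shows that \eqref{rel} forces a band structure on the Lax spectrum. Section \ref{sec5} recovers the solution from its bands and proves Theorem \ref{th2}.

\section{Jost functions on a bounded background}\label{sec2}

The points $z=x+iy$ and $w$ lie in the upper half-plane $\C_+$. Let $\B_\pm$ consist of the functions in $C_b^\infty(\R)$ with a bounded holomorphic extension to $\C_\pm$. Derivatives of functions in $\B_+$ are $O(1/(1+y))$. A star denotes the conjugate transpose, and $\psi^*(z)=\psi(\bar z)^*$ for $\psi\in\B_-$.

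We write $L=L_u$ and $H^n_+=H^n\cap L^2_+={\rm Dom}\,L^n$. The reproducing kernel $\kappa_w(x)=i/(2\pi(x-\bar w))$ satisfies $\ip f{\kappa_w}=f(w)$ and $\|\kappa_z\|^2=1/(4\pi y)$. The Poisson extension of $u$ is
\begin{equation}\label{poisson}
u(z)=\frac1{2y}-\frac{\ip{L\kappa_z}{\kappa_z}}{\|\kappa_z\|^2}.
\end{equation}

{\bf The Lax pair.} The function $V=\frac12(u_x+i|D|u)=\partial_zu(z)$ lies in $\B_+$ and is $O(1/(1+y))$. Put $M_+=i\partial_x^2+2V$ and $M_-=i\partial_x^2-2\bar V$. For any real $u$, expanding the products gives
\begin{equation}\label{lax}
(\partial_t-M_-)(D-u)-(D-u)(\partial_t-M_+)=-(u_t+2uu_x-|D|u_x).
\end{equation}
Now let $u$ be a bounded solution. On $L^2_+$ define
$$
P=M_++2iDL=iL^2+B,\qquad B=i(\T_{|D|u}-\T_u^2).
$$
Then $P$ is skew-symmetric, and $\Pi M_-\Pi=-M_+^*=P-2iLD$. Since $M_\pm$ preserve the Hardy spaces of $\C_\pm$, \eqref{lax} yields $\partial_tL=\Pi M_-L-LM_+=[P,L]=[B,L]$.

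The operator $B$ is bounded on every $H^n_+$. Let $U(t)$ solve $\partial_tU=BU$, $U(0)=1$, and set $W(t)=U(t)e^{itL(0)^2}$. This unitary operator preserves every $H^n_+$ and satisfies
$$
\partial_tW=PW,\qquad L(t)W(t)=W(t)L(0).
$$

{\bf The Jost kernel.} For $\zeta\notin\sigma(L)$ put $R=(L-\zeta)^{-1}$ and
\begin{equation}\label{K}
K_\zeta(z,w)=2\pi\ip{R^2\kappa_w}{\kappa_z}-2\pi i(z-\bar w)\ip{R\kappa_w}{\kappa_z}=\overline{K_{\bar\zeta}(w,z)} .
\end{equation}
Let $m_x$ be $2\pi$ times the spectral measure of $L$ for the vector $\kappa_x\in H^{-1}_+$, $x\in\R$. We prove three properties.

\begin{enumerate}
\item[(P1)] The kernel $K_\zeta$ has rank at most one. As $y\to0$, $K_\zeta(z,z)$ tends to $K_\zeta(x,x):=\int(\lambda-\zeta)^{-2}dm_x(\lambda)$, uniformly in $x$.
\item[(P2)] For real $\nu\notin\sigma(L)$ we have $K_\nu(z,w)=\varphi(z)\overline{\varphi(w)}$, where $\varphi\in\B_+$, $\inf_\R|\varphi|>0$, and $\psi=(D-u-\nu)\varphi\in\B_-$. Moreover, $\varphi\psi^*\to1$ uniformly as $y\to\infty$.
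\item[(P3)] The phase of $\varphi$ can be chosen as a function of $t$ so that $\Phi=e^{-i\nu x-i\nu^2t}\varphi$ and $\Psi=e^{-i\nu x-i\nu^2t}\psi$ satisfy
\begin{equation}\label{lin}
(D-u)\Phi=\Psi,\qquad \Phi_t=M_+\Phi,\qquad \Psi_t=M_-\Psi .
\end{equation}
\end{enumerate}

Call $\varphi\in(x+i)H^1_+$ a \emph{Jost solution} if $\psi=(D-u-\zeta)\varphi\in(x-i)L^2_-$. Suppose that $\psi(\bar z)=0$ for some $z$ with $y>\|R\|$. Then $f=\varphi/(\cdot-\bar z)$ satisfies $(L-\zeta)f=if/(\cdot-\bar z)$, so $\|f\|\le\|R\|\|f\|/y$ and $f=0$. Thus the Jost solutions form a space of dimension at most one.

Put $g_n=R^n\kappa_w$ and $g_n^-=-(1-\Pi)(ug_n)$, so that $(D-u-\zeta)g_n=g_{n-1}+g_n^-$. Since $K_\zeta(\cdot,w)=2\pi(g_2-i(x-\bar w)g_1)$, we find
\begin{equation}\label{jost}
(D-u-\zeta)K_\zeta(\cdot,w)=1+2\pi g_2^--2\pi i(x-\bar w)g_1^- .
\end{equation}
Hence every $K_\zeta(\cdot,w)$ is a Jost solution, which gives the rank. The map $R:H^{-1}_+\to L^2_+$ is an isomorphism. As $y\to0$ we have $\kappa_z\to\kappa_x$ in $H^{-1}$ uniformly in $x$, and $y\ip{R\kappa_z}{\kappa_z}=O(\sqrt y)$. This proves (P1).

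For real $\nu$ the kernel is Hermitian, and $K_\nu(x,x)=2\pi\|R\kappa_x\|^2$ is bounded above and below. So $K_\nu(z,w)=\varphi(z)\overline{\varphi(w)}$ with a Jost solution $\varphi$. Take $w=x_0+iy_0$ with $y_0$ small and fixed. Uniformly in $x_0$, $|\varphi(w)|$ is bounded below and $g_1,g_2$ are bounded in each $H^n$. Therefore each derivative of $\varphi=K_\nu(\cdot,w)/\overline{\varphi(w)}$ at $x_0$ is bounded uniformly in $x_0$. It follows that $\varphi\in\B_+$ and $\psi\in\B_-$, with bounds that are locally uniform in $t$. Evaluating \eqref{jost} at $\bar w$ gives $\psi(\bar w)\overline{\varphi(w)}=1+2\pi g_2^-(\bar w)=1+O(1/{\rm Im}\,w)$. This proves (P2).

On a compact time interval, take $\tilde\varphi=K_\nu(\cdot,w)$ with ${\rm Im}\,w$ small. It is nonzero, and it is smooth in $t$ with values in every $(x+i)H^n_+$. By \eqref{lax}, $(\partial_t-M_+-2\nu\partial_x)\tilde\varphi$ is again a Jost solution, hence a multiple of $\tilde\varphi$. After multiplying by a function of $t$, we get a Jost solution with $\varphi_t=M_+\varphi+2\nu\varphi'$ and $\psi_t=M_-\psi+2\nu\psi'$, which is \eqref{lin}. Then $(\varphi\psi^*)_t$ is the $x$-derivative of a function in $\B_+$. So the normalization in (P2) is conserved, and (P3) follows.

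\section{Derivation of multi-breathers on a bounded background}\label{sec3}

Let $\Lambda={\rm diag}(\nu_1,\dots,\nu_N)$. From now on in this section, $\varphi,\psi,\Phi,\Psi$ are the columns formed by the functions of (P2) and (P3) for $\nu_1,\dots,\nu_N$.

\medskip
{\bf The matrix $\tau$.} We look for $\tau$, with $\tau_{jj}'\in\B_+$ and $\tau_{jm}\in\B_+$ for $j\ne m$, such that on the real line
\begin{equation}\label{tau}
\tau'-i[\Lambda,\tau]=\varphi\psi^*,\qquad \tau-\tau^*=i\varphi\varphi^* .
\end{equation}
These equations are compatible because $\varphi'=i(u+\Lambda)\varphi+i\psi$ implies
\begin{equation}\label{wr}
(\varphi\varphi^*)'-i[\Lambda,\varphi\varphi^*]=i(\psi\varphi^*-\varphi\psi^*).
\end{equation}
At $t=0$, let $\tau_{jj}$ be a primitive of $\varphi_j\psi_j^*$ with ${\rm Im}\,\tau_{jj}=\frac12|\varphi_j|^2$ on $\R$. Its real constant is the $j$th phase. For $\nu_j<\nu_m$ put
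$$
\tau_{jm}(z)=-i\int_0^\infty e^{-(\nu_m-\nu_j)s}(\varphi_j\psi_m^*)(z+is)\,ds,\qquad \tau_{mj}=\overline{\tau_{jm}}+i\varphi_m\overline{\varphi_j}\ \text{ on }\R .
$$
By \eqref{wr}, both entries solve \eqref{tau}. The entry $\tau_{mj}$ is bounded and $(D-\nu_m+\nu_j)\tau_{mj}\in\B_+$. So it has no negative frequencies and lies in $\B_+$. This solution of \eqref{tau} is unique up to the $N$ phases.

For other times, we define $\tau$ by
\begin{equation}\label{taut}
\tau_t=i[\Lambda^2,\tau]+i(\varphi'\psi^*-\varphi\psi^{*\prime})+\Lambda\varphi\psi^*+\varphi\psi^*\Lambda .
\end{equation}
The source terms lie in $\B_+$, so the conditions on the entries persist. In terms of $\Omega=e^{-i\Lambda x-i\Lambda^2t}\,\tau\,e^{i\Lambda x+i\Lambda^2t}$, equations \eqref{tau} and \eqref{taut} become
\begin{equation}\label{Om}
\Omega'=\Phi\Psi^*,\qquad \Omega-\Omega^*=i\Phi\Phi^*,\qquad \Omega_t=i(\Phi'\Psi^*-\Phi\Psi^{*\prime}).
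\end{equation}
By \eqref{lin} and the last equation, $(\Phi\Psi^*)_t=(\Omega_t)'$ and $(i\Phi\Phi^*)_t=\Omega_t-\Omega_t^*$. Hence \eqref{tau} holds at all times. From \eqref{taut} and (P2) we also obtain
\begin{equation}\label{drift}
\tau_{jj}(z,t)-\tau_{jj}(z,0)\to-c_jt\qquad\text{as }y\to\infty .
\end{equation}

{\bf Absence of zeros.} Let ${\rm Im}\,\tau=(\tau-\tau^*)/2i$, and subtract from it the Poisson extension of $\frac12\varphi\varphi^*$. The difference is harmonic, has bounded gradient, and vanishes on $\R$. It is therefore linear in $y$, and it equals $yI$ by (P2). Consequently
\begin{equation}\label{herg}
{\rm Im}\,\tau(z)\ge yI,\qquad \tau(z)=zI+O(\log(2+|z|)),
\end{equation}
where the second bound follows by integrating $\tau_{jj}'-1=O(1/(1+y))$. In particular, $\|\tau^{-1}\|\le1/y$.

Now fix $x\in\R$ and a unit vector $a\in\C^N$. Put $\epsilon=|\tau(x)a|$ and $f(z)=a^*\tau(z)a$, and suppose that $\epsilon\le1$. By \eqref{tau}, $|\varphi^*a|^2=2\,{\rm Im}f(x)\le2\epsilon$, and so $|\tau^*a|\le C\sqrt\epsilon$. The first equation in \eqref{tau} then gives $|f'(x)|\le C\sqrt\epsilon$. Since $f''$ is bounded in $\C_+$,
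$$
y\le{\rm Im}f(x+iy)\le\epsilon+C\sqrt\epsilon\,y+Cy^2\qquad\text{for all }y>0 .
$$
Taking $y=1/(2C)$ bounds $\epsilon$ from below, uniformly in $x$ and locally uniformly in $t$. As $\tau'$ is bounded, $\tau^{-1}$ is bounded in the closed half-plane. By \eqref{herg}, it is $O(1/|z|)$.

\medskip
{\bf Verification of the equation.} Put
$$
\gamma=\partial_x\log\det\tau=\psi^*\tau^{-1}\varphi=\Psi^*\Omega^{-1}\Phi\in\B_+ .
$$
Then $\hat u=u+i\gamma-i\bar\gamma$ lies in $C^\infty(\R;C_b^\infty)$, $\hat u-u=O(1/|x|)$, and the function $V$ associated with $\hat u$ is $V+i\gamma'$. Let $\hat\Phi=\Omega^{-1}\Phi$ and $\hat\Psi=(\Omega^*)^{-1}\Psi$. From \eqref{Om},
$$
\hat\Phi'=\Omega^{-1}\Phi'-\gamma\hat\Phi,\qquad \Omega^{-1}\Psi=\hat\Psi-i\bar\gamma\hat\Phi,\qquad \gamma'+\gamma^2=\Psi^{*\prime}\hat\Phi+\hat\Psi^*\Phi' .
$$
The first two identities give $(D-\hat u)\hat\Phi=\hat\Psi$. Differentiating once more, we obtain
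$$
\hat\Phi_t-i\hat\Phi''=\big[2V+i(\Psi^{*\prime}\hat\Phi+\hat\Psi^*\Phi'+\gamma'-\gamma^2)\big]\hat\Phi=2(V+i\gamma')\hat\Phi ,
$$
and in the same way $\hat\Psi^*_t+i\hat\Psi^{*\prime\prime}=-2(V+i\gamma')\hat\Psi^*$. Thus $\hat\Phi,\hat\Psi$ solve \eqref{lin} for $\hat u$. The vector $\hat\Phi$ never vanishes, so \eqref{lax} shows that $\hat u$ solves \eqref{BO}.

The components of $\tau^{-1}\varphi$ lie in $H^1_+$, and those of $(\tau^*)^{-1}\psi$ lie in $L^2_-$. By \eqref{herg}, $(\tau^{-1}\varphi)_j\sim\varphi_j/x$ as $|x|\to\infty$. So this component is a nonzero eigenfunction of $L_{\hat u}$ with eigenvalue $\nu_j$. The essential spectrum is unchanged, because $\hat u-u$ decays.

\medskip
{\bf Periodicity for $N=1$.} Suppose that $u$ satisfies \eqref{rel} and $c_1=c$. By uniqueness in \eqref{tau}, $\tau(z+cT,t+T)-\tau(z,t)$ does not depend on $z$. By (P2) and \eqref{drift}, it tends to $cT-cT=0$ as $y\to\infty$. Hence $\hat u$ satisfies \eqref{rel}.

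\medskip
{\bf Example: the traveling periodic wave.} Let $\lambda_0=-\frac12(c_0+k)$, $\mu_0=\lambda_0+k$, and $\rho=(1+e^{ik(x-c_0t-\xi_0)-\phi})^{-1}$. Then
$$
u_{\rm per}=k(\rho+\bar\rho-1),\qquad \rho'=-ik\rho(1-\rho),\qquad k^2\rho\bar\rho=-\lambda_0u_{\rm per}.
$$
Put $\alpha_j=\nu_j-\lambda_0$, $\beta_j=\nu_j-\mu_0$, and $n_j=(-\nu_j\alpha_j\beta_j)^{-1/2}$. The three identities show that $\varphi_j=n_j(\alpha_j-k\rho)$ and $\psi_j=-\nu_jn_j(\beta_j+k\bar\rho)$ are the functions of (P2), up to phases that do not affect $\det\tau$. They also show that the solution of \eqref{tau} and \eqref{drift} is
$$
\tau_{jj}=x-c_jt-x_j+\frac i{c_j}+\frac{ik(\rho-\frac12)}{\alpha_j\beta_j},\qquad
\tau_{jm}=-i\nu_mn_jn_m\Big(\frac{\alpha_j\beta_m}{\nu_j-\nu_m}+k\rho\Big).
$$
Take the matrix called $F'$ in \cite[Theorem 1]{CP}, with rows numbered $0,\dots,N$, and multiply row $j\ge1$ by $i/c_j$. The corner entry is $1/\rho$. The other entries in column $0$ are $-i/\beta_j$, and those in row $0$ are $k/\alpha_m$. The Schur complement $A$ of the corner has entries
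$$
A_{jj}=\tau_{jj},\qquad A_{jm}=\frac i{\nu_m-\nu_j}+\frac{ik\rho}{\beta_j\alpha_m}=\frac{n_j\alpha_j}{n_m\alpha_m}\,\tau_{mj}.
$$
Therefore $\det F'=\rho^{-1}\prod_j(-ic_j)\det\tau\ne0$. The other determinant in \cite{CP} satisfies $\det F'=(-1)^Ne^{ik(x-c_0t-\xi_0)-\phi}\,\overline{\det F}$, so it does not vanish either. Their solution $i\partial_x\log(\det F'/\det F)$ is exactly \eqref{hat}. This completes the proof of Theorem \ref{th1}.

\section{Periodicity in time and the Lax spectrum}\label{sec4}

Let $S$ be multiplication by $e^{i\eta x}$ on $L^2_+$, where $0<\eta<1$. Then $Q=1-SS^*$ is the projection onto the frequencies in $[0,\eta]$. Every bounded solution has the following properties.

\begin{enumerate}
\item[(P4)] If $f\in\bigcap_nH^n_+$, then $\eta^{-1}[W(t),S]f\to2itW(t)L(0)f$ in $L^2$ as $\eta\to0$.
\item[(P5)] $\|(W(t)-1)Q\|\le C_t\,\eta$.
\item[(P6)] The solution is determined by $u(\cdot,0)$; see also \cite{Wa}.
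\end{enumerate}

Write $Pf=iD^2f-2iD_+(uf)+2Vf$, where $D_+=\max(D,0)$. Then
$$
[P,S]f=S\big((2i\eta D+i\eta^2)f-2i((D+\eta)_+-D_+)(uf)\big).
$$
So $\eta^{-1}[P,S]f$ is bounded by $C\|f\|_{H^1}$ and tends to $2iLf$. Integrating $\partial_t(W^*SWf)=-W^*[P,S]Wf$ gives (P4).

For (P5), let $f=Qf$ and write $Pf=iD^2f-2\Pi(uf')-2\Pi(\bar Vf)$. The first two terms are $O(\eta)\|f\|$, and the third lies in the range of $Q$. If $g=Qg$, then $f\bar g$ has its frequencies in $[-\eta,\eta]$, and Bernstein's inequality gives
$$
\Big|\int\bar Vf\bar g\,dx\Big|\le\|u\|_\infty\big(\|(f\bar g)'\|_{L^1}+\||D|(f\bar g)\|_{L^1}\big)\le C\eta\|f\|\|g\| .
$$
Thus $\|Pf\|\le C\eta\|f\|$, and integrating $\partial_tW^*f=-W^*Pf$ gives (P5).

For (P6) we follow \cite{Ge}. If $\hat f\in C_c^\infty(0,\infty)$, then (P4) gives $xW(t)f=W(t)(x-2tL(0))f$. So $W(t)^*\kappa_z$ is orthogonal to the range of $x-2tL(0)-z$ on such $f$. This range has a one-dimensional orthogonal complement. Indeed, $x-2tD$ is unitarily equivalent to $x$, and a bounded symmetric perturbation preserves deficiency indices. Hence $u(\cdot,0)$ determines $W(t)^*\kappa_z$ up to a factor, and then determines $u(z,t)$ by \eqref{poisson}.

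\medskip
Now assume \eqref{rel}. The Galilean transformation $u\mapsto u(x+ct,t)-c/2$ shifts the Lax spectrum by $c/2$, and it respects \eqref{hat} and \eqref{wave}. So we may take $c=0$. Then $W=W(T)$ commutes with $L=L(0)$, and $W(nT)=W^n$. Let $\mathcal E$ be the joint spectral measure of $L$ and $W=e^{i\omega}$ on the cylinder of points $(\lambda,\omega)\in\R\times(\R/2\pi\Z)$. Put $dM_{z,w}=2\pi\,d\ip{\mathcal E\kappa_w}{\kappa_z}$. This measure has finite moments of all orders.

\medskip
{\bf A transport equation.} Let $Z=\partial_\lambda+2T\lambda\,\partial_\omega$. We claim that
\begin{equation}\label{transport}
\int\big(Zf+i(z-\bar w)f\big)\,dM_{z,w}=0
\end{equation}
whenever $f=(1-e^{i\omega})f_1$ with $f_1$ smooth and compactly supported.

First take $f_1=e^{in\omega}/(\lambda-\zeta)$ with $\zeta\notin\R$, and put $G=f(L,W)=(1-W)W^nR$. We have $S\kappa_w=e^{i\eta\bar w}(1-Q)\kappa_w$ and $\ip{Sg}{\kappa_z}=e^{i\eta z}\ip g{\kappa_z}$. By (P5), $\|GQ\kappa_w\|=o(\eta)$. Hence
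$$
\eta^{-1}\ip{[G,S]\kappa_w}{\kappa_z}\to-i(z-\bar w)\ip{G\kappa_w}{\kappa_z}.
$$
On the other hand,
$$
[G,S]=[W^n-W^{n+1},S]R-(1-W)W^nR[L,S]R,\qquad [L,S]g=\eta Sg-Q\Pi(e^{i\eta x}ug).
$$
The last term tends to zero in $L^2$ for each $g$, so by (P5) it contributes $o(\eta)$. With (P4) we get $\eta^{-1}[G,S]\kappa_w\to(Zf)(L,W)\kappa_w$. This proves \eqref{transport} for these $f_1$. Stieltjes inversion in $\zeta$ and summation of the Fourier series in $\omega$ give the claim.

\medskip
{\bf Decomposition into intervals.} Take $f_1=g(\lambda)\chi(\omega/\epsilon)$, where $\chi$ is a cutoff equal to one near zero, and let $\epsilon\to0$. Then \eqref{transport} shows that $\lambda M_{z,w}=0$ on the line $\omega=0$. Thus $\ker(W-1)\subset\ker L$. Let $E_0(z,w)$ be the mass of $M_{z,w}$ on that line. It is $2\pi$ times the reproducing kernel of $\ker(W-1)$.

The strip $0<\omega<2\pi$ is the disjoint union of the integral curves of $Z$. These are the arcs
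$$
\omega\equiv T(\lambda^2-\ell^2)\pmod{2\pi},\qquad \ell<\lambda<\ell^+,
$$
where $\ell\in\R$ and $\ell^+$ is the least number above $\ell$ with $T((\ell^+)^2-\ell^2)\in2\pi\Z$. The lengths $\ell^+-\ell$ are bounded, and
\begin{equation}\label{length}
\text{either }\ \ell^+=-\ell\quad\text{or}\quad \ell^+-\ell\ge C^{-1}(1+|\ell|)^{-1}.
\end{equation}

Fix a compact interval $I$ and a Borel set $\Delta$ of arcs that lie over all of $I$. For $I'\subset I$, let $\mathcal E(\Delta,I')$ be the spectral projection for the points of these arcs with $\lambda\in I'$. In the coordinates $(\lambda,\omega-T\lambda^2)$ we have $Z=\partial_\lambda$. So \eqref{transport} gives
$$
2\pi\ip{\mathcal E(\Delta,I')\kappa_w}{\kappa_z}=A_\Delta(z,w)\int_{I'}e^{i\lambda(z-\bar w)}d\lambda
$$
with a positive semidefinite kernel $A_\Delta$. Let $\mathcal N_\Delta$ be the Hilbert space of holomorphic functions with reproducing kernel $A_\Delta$. The map
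$$
\mathcal E(\Delta,I')\kappa_w\mapsto(2\pi)^{-1/2}1_{I'}(\lambda)e^{-i\lambda\bar w}A_\Delta(\cdot,w)
$$
preserves inner products. It extends to a unitary map from the range of $\mathcal E(\Delta,I)$ onto $L^2(I;\mathcal N_\Delta)$. Its inverse sends $g\otimes a$ to the product $a\check g$, where $\check g(z)=(2\pi)^{-1/2}\int g(\lambda)e^{i\lambda z}d\lambda$.

Let $a_1,\dots,a_n$ be taken from orthonormal systems in the spaces $\mathcal N_\Delta$ for one or several disjoint sets $\Delta$. If $\|g\|=1$, the functions $a_j\check g$ are orthonormal in the range of $1_I(L)$. On this range the $H^1$ norm is bounded by the $L^2$ norm, so point evaluations on $\R$ are uniformly bounded. Bessel's inequality with $g=|I|^{-1/2}e^{-i\lambda x}$ gives $\sum_j|a_j(x)|^2\le C_I$. Hence
$$
n=\sum_j\int|a_j\check g|^2dx\le C_I .
$$
So only finitely many arcs over $I$ carry spectral measure, and each has a finite-dimensional space $\mathcal N$.

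Letting $I$ vary, we obtain countably many intervals $I_j=(\lambda_j,\mu_j)$ with $\mu_j=\lambda_j^+$, possibly repeated, and functions $a_j$ such that
\begin{equation}\label{expand}
2\pi\ip{f(L)\kappa_w}{\kappa_z}=\sum_ja_j(z)\overline{a_j(w)}\int_{I_j}f(\lambda)e^{i\lambda(z-\bar w)}d\lambda+f(0)E_0(z,w).
\end{equation}
Each $a_j$ is bounded on $\R$, and $\|a_j\check g\|=\|\check g\|$ for $g\in L^2(I_j)$. By polarization, $|a_j|^2-1$ has no frequencies in $(-k_j,k_j)$, where $k_j=\mu_j-\lambda_j$. So the Poisson extension of $|a_j|^2$ tends to $1$ as $y\to\infty$.

\medskip
{\bf The intervals do not overlap.} For $z=iy$ put $h_y(\zeta)=\ip{R\kappa_z}{\kappa_z}/\|\kappa_z\|^2$. This is the Stieltjes transform of a probability measure whose moments are bounded for $y\ge1$. Choose $y_n\to\infty$ such that $h_{y_n}\to h$, where $h$ is again the transform of a probability measure. For $\zeta\notin\R$, \eqref{K} gives
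\begin{equation}\label{diag}
K_\zeta(z,z)=h_y(\zeta)+\frac{h_y'(\zeta)}{2y},\qquad
\Big\|\frac{K_\zeta(\cdot,z)}{\cdot-\bar z}+2\pi iR\kappa_z\Big\|\le\frac Cy\|\kappa_z\| .
\end{equation}
By (P1), $K_\zeta(z,z)K_\zeta(x,x)=K_\zeta(x,z)\overline{K_{\bar\zeta}(x,z)}$. Integrating against the Poisson kernel, we find
$$
K_\zeta(z,z)\int\frac{d\bar m_y(\lambda)}{(\lambda-\zeta)^2}=h_y'(\zeta)+O(1/y),\qquad \bar m_y:=\frac y\pi\int\frac{m_x\,dx}{x^2+y^2}.
$$
Along $y_n$, the integral on the left therefore tends to $h'/h$. The exponential representation of a Herglotz function gives
$$
\frac{h'(\zeta)}{h(\zeta)}=\int\frac{\varrho(\lambda)\,d\lambda}{(\lambda-\zeta)^2},\qquad \varrho=\frac1\pi\arg h(\lambda+i0)\in[0,1].
$$
All these measures vanish below $-\|u\|_\infty$, and $\int(1+\lambda^2)^{-1}d\bar m_y$ is bounded. Hence $\bar m_{y_n}\to\varrho\,d\lambda$ vaguely. By \eqref{expand}, $m_x\ge\sum_j|a_j(x)|^21_{I_j}d\lambda$. It follows that $\sum_j1_{I_j}\le\varrho\le1$ almost everywhere, so the $I_j$ are disjoint.

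At most one $I_j$ is symmetric about zero. By \eqref{length}, the family is then locally finite and $k_j\ge C^{-1}(1+|\lambda_j|)^{-1}$ for all $j$. Let $\Sigma$ be the union of the closed intervals.

Put $p_j=e^{i\lambda_jz}a_j$ and $q_j=e^{ik_jz}p_j$. For $y\ge y_0>0$ we have $\|(1+|L|)^n\kappa_z\|^2\le C/y$. So \eqref{expand} bounds $\sum_j(1+|\lambda_j|)^{2n}|p_j(z)|^2(1-e^{-2k_jy})$, and the lower bound on $k_j$ yields
\begin{equation}\label{weights}
\sum_j(1+|\lambda_j|)^n|p_j(z)|^2\le C_{n,y_0}\qquad\text{for all }n\text{ and all }y\ge y_0 .
\end{equation}
Substituting \eqref{expand} in \eqref{K} and integrating by parts gives
\begin{equation}\label{mero}
K_\zeta(z,w)=\sum_j\Big(\frac{p_j(z)\overline{p_j(w)}}{\lambda_j-\zeta}-\frac{q_j(z)\overline{q_j(w)}}{\mu_j-\zeta}\Big)+\Big(\frac1{\zeta^2}+\frac{i(z-\bar w)}\zeta\Big)E_0(z,w).
\end{equation}
Thus $K_\zeta$ is meromorphic in the whole $\zeta$-plane. It has rank at most one, and so does its coefficient of $\zeta^{-2}$. Therefore $E_0(z,w)=e(z)\overline{e(w)}$, where either $e=0$ or $e$ spans $\ker L$.

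Now $m_x=\sum_j|a_j(x)|^21_{I_j}d\lambda+|e(x)|^2\delta_0$ with $|e|^2\in L^1$, and hence $\varrho=1_\Sigma$. Since $-\zeta h(\zeta)\to1$ as $\zeta\to-\infty$, the function $h$ is the product \eqref{h} taken over the connected components of $\Sigma$. It is negative in the interior of $\Sigma$ and positive on $\R\setminus\Sigma$.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{For a $T$-periodic solution, the Lax spectrum consists of nonoverlapping intervals of simple absolutely continuous spectrum with $T(\mu_j^2-\lambda_j^2)\in2\pi\Z$, and of at most one eigenvalue, which is simple and equal to zero.}}

\section{Derivation of all traveling breathers}\label{sec5}

{\bf The Baker--Akhiezer function.} Pass to a subsequence of $y_n$ and choose the phases of the $a_j$ so that $p_j(iy_n)\to r_j\ge0$. We have $q_j(iy)\to0$ and $y|e(iy)|^2\to0$. So \eqref{diag}--\eqref{mero} give $h(\zeta)=\sum r_j^2/(\lambda_j-\zeta)$.

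For real $\zeta$ below the spectrum, $|K_\zeta(z,iy)|^2=K_\zeta(z,z)K_\zeta(iy,iy)$ is bounded as $y\to\infty$, with $z$ fixed. By \eqref{mero}, $y\,e(iy)$ is then bounded, and we may assume that $y_ne(iy_n)\to b\ge0$. Hence $K_\zeta(z,iy_n)$ converges to
$$
Y(z,\zeta)=\sum_j\frac{r_jp_j(z)}{\lambda_j-\zeta}-\frac{b\,e(z)}\zeta .
$$
By (P1), $K_\zeta(iy_n,iy_n)K_\zeta(z,w)=K_\zeta(z,iy_n)K_\zeta(iy_n,w)$. In the limit this becomes an identity of meromorphic functions of $\zeta$:
\begin{equation}\label{fact}
h(\zeta)K_\zeta(z,w)=Y(z,\zeta)\overline{Y(w,\bar\zeta)} .
\end{equation}
We examine it at each kind of singular point.

\emph{The eigenvalue.} Suppose that $e\ne0$, and take $z$ with $e(z)\ne0$. Then $K_\zeta(z,z)>0$ for small real $\zeta\ne0$, so \eqref{fact} forces $h(\zeta)\ge0$ there. Hence $0\notin\Sigma$. The coefficient of $\zeta^{-2}$ gives $b^2=h(0)>0$. Put $\Gamma(z)=e(z)^{-1}\sum_jr_jp_j(z)/\lambda_j$. The coefficient of $\zeta^{-1}$ gives $\Gamma(z)+\overline{\Gamma(w)}=-ib(z-\bar w)-h'(0)/b$. Therefore, for some $x_0\in\R$,
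\begin{equation}\label{Gamma}
\Gamma(z)=-ib(z-x_0)-\frac{h'(0)}{2b}.
\end{equation}

\emph{Touching intervals.} If $\mu_j=\lambda_m$, then $h$ is regular and nonzero at this point. So $r_m=0$, and $Y$ and $K_\zeta$ are regular there. Thus $a_j$ and $a_m$ differ by a unimodular constant, and we merge the two intervals. From now on, $[\lambda_j,\mu_j]$ are the components of $\Sigma$, in increasing order. Formulas \eqref{expand} and \eqref{weights} remain valid, all $r_j>0$, and the bounded bands satisfy \eqref{res} with $c=0$.

\emph{Right edges.} The function $h$ has a simple zero at $\mu_j$. So \eqref{fact} gives $Y(z,\mu_j)\overline{Y(w,\mu_j)}=h'(\mu_j)q_j(z)\overline{q_j(w)}$, and there are real $\theta_j$ with
\begin{equation}\label{edge}
\sum_m\frac{r_mp_m}{\lambda_m-\mu_j}-\frac{b\,e}{\mu_j}=\sqrt{h'(\mu_j)}\,e^{i(k_jz+\theta_j)}p_j .
\end{equation}
The term with $e$ is omitted if $e=0$.

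\emph{Infinity.} As $\zeta\to-\infty$, \eqref{poisson} and \eqref{K} give $K_\zeta(z,z)=-\zeta^{-1}+u(z)\zeta^{-2}+O(\zeta^{-3})$. At leading order in \eqref{fact}, the holomorphic function $\sum r_jp_j+be$ has modulus one, so it is constant. Its limit along $iy_n$ is $\sum r_j^2=1$. Together with the next order, this gives
\begin{equation}\label{rec}
\sum_jr_jp_j+be=1,\qquad u(z)=\sum_j\lambda_jr_j^2-2\,{\rm Re}\sum_j\lambda_jr_jp_j(z).
\end{equation}
For $e=0$ we have obtained \eqref{sys} and \eqref{wave} at $t=0$.

\medskip
{\bf Uniqueness for the linear system.} The operator ${\rm diag}(\lambda_m)$ on $\ell^2$ has compact resolvent, and $r=(r_m)$ lies in its domain. So its compression to $r^\perp$ is self-adjoint with compact resolvent. An eigenvector of the compression with eigenvalue $\mu$ is a multiple of $(r_m/(\lambda_m-\mu))_m$, where $h(\mu)=0$. Hence $r$ and the vectors $h'(\mu_j)^{-1/2}(r_m/(\lambda_m-\mu_j))_m$ form an orthonormal basis.

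If $p\in\ell^2$ solves the homogeneous version of \eqref{sys}, Parseval's identity gives $\|p\|^2=\sum e^{-2k_jy}|p_j|^2$, where the sum is over the bounded bands. Thus $p=0$, and \eqref{sys} has at most one solution.

For a solution of \eqref{sys}, the same identity gives $\|p-r\|^2=\sum e^{-2k_jy}|p_j|^2$. Under \eqref{weights}, it follows that
\begin{equation}\label{infty}
p(z)\to r\qquad\text{as }y\to\infty .
\end{equation}

Uniqueness also proves the ``if'' part of Theorem \ref{th2}. Under \eqref{res}, the system \eqref{sys} is invariant under $(z,t)\mapsto(z+cT,t+T)$. So $v$ satisfies \eqref{rel}, and by Section \ref{sec3} so does a breather of speed $c$ on $v$.

\medskip
{\bf Limits of translates.} Let $s_n\in\R$ be such that $e^{ik_js_n}\to e^{i\sigma_j}$ for every bounded band. If $e\ne0$, assume also that $|s_n|\to\infty$, so that $e(z+s_n)\to0$. By \eqref{weights}, the sequence $p(z+s_n)$ is precompact in every polynomially weighted $\ell^2$ space. By \eqref{edge} and \eqref{rec}, each limit point solves \eqref{sys} with the phases $\theta_j+\sigma_j$. Uniqueness shows that $p(z+s_n)$ converges, and by \eqref{rec} so does $u(z+s_n)$. As $u\in C_b^\infty$, the translates $u(\cdot+s_n,0)$ converge locally uniformly on $\R$. The limit depends only on $\Sigma$ and the phases $\theta_j+\sigma_j$.

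\medskip
{\bf The case $e=0$.} The last paragraph shows that $u(s,0)$ is a continuous function on the closure of $\{(e^{ik_js})_j:s\in\R\}$ in the product torus. So $u(\cdot,0)$ is Bohr almost periodic. The same analysis applies at every time, with the same $\Sigma$ and with \eqref{weights} locally uniform in $t$. It remains to find $\theta_j(t)$.

Let $\zeta<\lambda_0$. By \eqref{fact}, $Y(\cdot,\zeta)/\sqrt{h(\zeta)}$ equals the function $\varphi$ of (P3) up to a phase that may depend on $t$. By \eqref{infty}, $Y\to h(\zeta)$ as $y\to\infty$, while $\varphi_t=M_+\varphi+2\zeta\varphi'=O(1/y)$. So this phase is constant, and $e^{-i\zeta z-i\zeta^2t}Y$ solves $\Phi_t=M_+\Phi$.

By analytic continuation in $\zeta$, this equation is also solved by the value at $\mu_j$ and by the residue at $\lambda_j$. According to \eqref{edge}, the ratio of these two nonzero solutions is a constant times $e^{i\theta_j(t)-i(\mu_j^2-\lambda_j^2)t}$. A ratio that depends only on $t$ must be constant. Hence $\theta_j(t)=\theta_j(0)+(\mu_j^2-\lambda_j^2)t$, and $u$ is a multi-phase wave. This is case (i).

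\medskip
{\bf The case $e\ne0$.} By recurrence on the torus, choose $s_n\to+\infty$ with $e^{ik_js_n}\to1$ for all bounded bands. A subsequence of $u(\cdot+s_n,\cdot)$ converges locally, with all derivatives, to a bounded $T$-periodic solution $v$. At $t=0$, $p(z+s_n)$ tends to the solution $p^0$ of \eqref{sys} with the phases $\theta_j$.

The Lax operators converge in the strong resolvent sense. So \eqref{expand} holds for $L_v$ with $p^0$ in place of $p$ and with $E_0=0$. By \eqref{infty}, $p_j^0\to r_j>0$ as $y\to\infty$. Hence $L_v$ has spectrum $\Sigma$ and no eigenvalue, and $p^0$ is the vector associated with $v$. By the previous case, $v$ is a multi-phase wave with spectrum $\Sigma$ and initial phases $\theta_j$. In particular, $v$ determines the phases of $u$.

We know that $0\notin\Sigma$. By \eqref{fact}, the function of (P2) for $v$ at $\nu=0$ is
$$
\varphi=\frac1b\sum_j\frac{r_jp_j^0}{\lambda_j},\qquad \varphi(iy)\to b\quad\text{as }y\to\infty .
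$$
Let $\tau$ be a corresponding scalar function from Section \ref{sec3}, and let $\hat v_s=v-2\partial_x\arg(\tau-s)$, $s\in\R$, be the breathers of speed zero on $v$.

The solution $\hat v_0$ is $T$-periodic, and its Lax operator has essential spectrum $\Sigma$ and the eigenvalue $0$. Its translates by $s_n$ tend to $v$ at $t=0$, because those of $v$ do and $\hat v_0-v$ decays. So $\hat v_0$ has the same phases $\theta_j$ as $u$. Denote its other data by $\hat p$, $\hat e$, $\hat\Gamma$, $\hat x_0$. The eigenfunction $\hat e$ is a multiple of $\varphi/\tau$, and the normalization $y_n\hat e(iy_n)\to b$ gives $\hat e=i\varphi/\tau$.

By \eqref{edge} and \eqref{rec}, the vectors $(p-p^0)/e$ and $(\hat p-p^0)/\hat e$ solve the same inhomogeneous linear system, whose homogeneous part is that of \eqref{sys}. So they are equal wherever $e\hat e\ne0$. Multiplying their components by $r_j/\lambda_j$ and summing gives
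$$
\Gamma-b\varphi/e=\hat\Gamma-b\varphi/\hat e .
$$
With \eqref{Gamma}, this reads
$$
e=\frac{i\varphi}{\tau-s},\qquad s=x_0-\hat x_0\in\R .
$$
Thus $e$ lies in the kernels of the Lax operators of both $u$ and $\hat v_s$. For $d=u(\cdot,0)-\hat v_s(\cdot,0)$ we get $\Pi(de)=0$. Then $d|e|^2$ is real and integrable and has no positive frequencies, so it vanishes. Since $e\ne0$ almost everywhere, $d=0$. By (P6), $u=\hat v_s$ for all times. This is case (ii), and Theorem \ref{th2} is proved.

\medskip
{\bf Example: the periodic background.} In the setting of Corollary \ref{cor}, Theorems \ref{th1} and \ref{th2} show that $v(\cdot,0)-u_{\rm per}(\cdot,0)$ is almost periodic and tends to zero at one end. So it vanishes, and $v=u_{\rm per}$ by (P6). The condition $-c/2\notin\sigma(L_v)$ means that $c>0$ and $|c-c_0|>k$. The example in Section \ref{sec3} identifies the breather with that of \cite{CP}. This proves the corollary. The same argument works with $u_{\rm per}$ replaced by any bounded solution whose initial datum is almost periodic.

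\medskip
{\bf Example: traveling waves.} If \eqref{rel} holds for every $T$, then \eqref{res} forces every bounded band to be centered at $-c/2$. So there is at most one bounded band. If there is one, case (ii) is impossible, and \eqref{sys}--\eqref{wave} give the wave \eqref{per} up to a Galilean transformation. If there is none, $u$ is a constant or a solitary wave on a constant. This recovers the classification of Amick and Toland \cite{AT} for bounded solutions in our sense.

\end{document}
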